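\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}

\title{Tight Bounds for All Frequency Moments\\ on Adversarial Turnstile Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
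\maketitle

\begin{abstract}
A streaming algorithm is adversarially robust if it remains correct when updates are chosen after seeing its earlier outputs. Woodruff and Zhou (FOCS 2021) showed that, on insertion-only streams, robust $F_p$ estimation needs no overhead in the accuracy $\eps$ when $p\in[0,2]$ or $p>2$ is an integer. With deletions, the same conclusion was recently reached for $p=2$ by Gribelyuk \emph{et al.}

We prove it for every real $p\ge0$. On arbitrary turnstile streams of polynomial length, our robust $(1+\eps)$-approximation algorithms use $\eps^{-2}\polylog n$ bits for $p\le2$ and $\eps^{-2}n^{1-2/p}\polylog n$ bits for $p>2$. Both bounds match the lower bounds for \emph{oblivious} streams up to polylogarithmic factors. For $p>2$, no $(1+\eps)$-approximation in sublinear space was known for long turnstile streams, and for non-integer $p>2$ our bound is new even without deletions. The same framework shows that \emph{every} linear sketch of $S$ bits for an estimation problem can be turned into a robust turnstile algorithm with $\poly(S,\log n)$ bits and the same approximation guarantee.
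\end{abstract}

\section{Introduction}
A data stream describes a vector $x\in\Z^n$ by a sequence of changes to its coordinates, and a streaming algorithm must estimate statistics of $x$ with far fewer than $n$ bits of memory. The standard benchmarks are the frequency moments $F_p(x)=\sum_i|x_i|^p$, where $F_0$ counts the nonzero coordinates. We write $\tO(\cdot)$ and $\tilde\Theta(\cdot)$ to hide factors polylogarithmic in $n$. When the stream is fixed in advance, the space needed for a $(1+\eps)$-approximation is $\tilde\Theta(\eps^{-2})$ for $p\le2$ and $\tilde\Theta(\eps^{-2}n^{1-2/p})$ for $p>2$, as long as these quantities are below $n$. See \cite{Woo04,KNW10,Gan12} for the lower bounds.

\paragraph{Adversarially robust streaming model.}
Those algorithms lose their guarantees when the stream depends on their outputs. For insertion-only streams, Ben-Eliezer \emph{et al.}~\cite{BJWY20} restored correctness with a space overhead of $\tO(1/\eps)$, and Hassidim \emph{et al.}~\cite{HKM20} lowered it to $\tO(1/\sqrt\eps)$ using differential privacy. Woodruff and Zhou~\cite{WZ21} introduced difference estimators and removed the overhead in $\eps$ for $p\in[0,2]$ and for integers $p>2$. Their construction for $p>2$ rests on a finite binomial expansion and does not cover other exponents.

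\paragraph{Turnstile streams.}
With deletions, the bound of \cite{WZ21} for $p\le2$ is $\tO(\lambda/\eps)$, where the twist number $\lambda$ can be as large as the stream length. The bounds of \cite{HKM20,BEO22,ACSS23} also grow polynomially with the stream length in the worst case, and a single linear sketch cannot be robust~\cite{HW13,GLW25}. Gribelyuk, Lin, Woodruff, Yu, and Zhou overcame this barrier by letting fresh sketches learn from older ones. They obtained $\tO(\eps^{-4})$ bits for $F_2$~\cite{GLW26a}, and then $\poly(1/\eps,\log n)$ bits for all $p\in[0,2]$~\cite{GLW26b}. Most recently, Gribelyuk, Lin, Lyu, Majid, Woodruff, Yu, and Zhou~\cite{GLL26} gave a near-optimal mechanism for adaptive data analysis and used it to reach $\tO(\eps^{-2})$ bits for $F_2$.

To our knowledge, $p=2$ is the only exponent for which the robust turnstile complexity is known. For $p>2$ and streams of arbitrary polynomial length, only constant-factor approximations were known in sublinear space~\cite{GLW26a}. This leaves the following question:
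\begin{center}
\emph{Is there any frequency moment for which an adaptive adversary with deletions\\ forces more than a polylogarithmic increase in space?}
\end{center}

\subsection{Our Contributions}
We show that there is none.

\begin{theorem}\label{thm:main}
Fix any real $p\ge0$. For every $\eps\in(0,1)$ there is an adversarially robust algorithm for turnstile streams of length $\poly(n)$ that, with high probability, outputs a $(1+\eps)$-approximation to $F_p$ at all times. It uses:
\begin{enumerate}
\item $\tO(\eps^{-2})$ bits if $p\in[0,2]$. (See Theorem~\ref{thm:small}.)
\item $\tO(\eps^{-2}n^{1-2/p})$ bits if $p>2$. (See Theorem~\ref{thm:large}.)
\end{enumerate}
\end{theorem}

The theorem needs no bound on the flip or twist number, no random oracle, and no cryptographic assumption. The case $p=2$ is due to \cite{GLL26}, and every other case is new. We also obtain $\tO(\eps^{-2})$ bits for Shannon entropy (Corollary~\ref{cor:entropy}). Figure~\ref{fig:results} compares these bounds with earlier work. We do not optimize logarithmic factors, and those of \cite{WZ21} remain smaller in the insertion-only cases they cover. We do not consider sliding windows.

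\begin{figure}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}\hline
Problem & Insertion-only & Turnstile, previous & Turnstile, this paper\\\hline\hline
$F_p$, $0\le p<2$ & $\eps^{-2}$ \cite{WZ21} & $\poly(1/\eps)$ \cite{GLW26b} & $\eps^{-2}$\\\hline
$F_2$ & $\eps^{-2}$ \cite{WZ21} & $\eps^{-2}$ \cite{GLL26} & $\eps^{-2}$\\\hline
$F_p$, integer $p>2$ & $\eps^{-2}n^{1-2/p}$ \cite{WZ21} & $n$ & $\eps^{-2}n^{1-2/p}$\\\hline
$F_p$, other $p>2$ & $\eps^{-2.5}n^{1-2/p}$ \cite{HKM20} & $n$ & $\eps^{-2}n^{1-2/p}$\\\hline
Entropy & $\eps^{-2}$ \cite{WZ21} & $\poly(1/\eps)$ \cite{GLW26b} & $\eps^{-2}$\\\hline
\end{tabular}
\caption{Robust space bounds for accuracy $\eps$ on streams of arbitrary polynomial length, up to $\polylog n$ factors.}\label{fig:results}
\end{figure}

Our framework is not specific to moments.

\begin{theorem}[Informal, see Theorem~\ref{thm:general}]\label{thm:informal}
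If an estimation problem has an oblivious linear sketch of $S$ bits, including its seed, then it has an adversarially robust turnstile algorithm with the same approximation guarantee and $\poly(S,\log n)$ bits.
\end{theorem}

The closest earlier result is the weak equivalence theorem of \cite{GLW26b}, which applies to norms and loses a factor $O(S)$ in the approximation. For general streaming algorithms, no transformation of this kind exists~\cite{KMNS21}.

\subsection{Overview of Our Techniques}

\paragraph{A chain of learners.}
We start from the estimator--corrector--learner idea of \cite{GLW26a}. An old sketch knows the past, but can reveal only a little before it is compromised. A young sketch is easy to replace, but has missed the past. The old sketch therefore corrects the young one until their predictions agree. We use a chain of $O(\log n)$ such levels.

\paragraph{Learning separately for each seed.}
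For each seed $\omega$ of a small sketch, we run an online learner on a hypothesis about what \emph{that sketch} would have recorded in the past. The prediction of a level is an expectation over $\omega$, so comparing two levels is a statistical query. Following \cite{GLL26}, about $\sqrt K/\eps+\eps^{-2}$ sampled seeds support $K$ corrections. Our goal is thus to make $K=\tO(\eps^{-2})$ suffice.

\paragraph{Moving targets.}
The obstacle is that the hypothesis of a parent level keeps changing while its child learns it. For $F_2$, \cite{GLL26} handle this by rescaling. We need a method that also works outside Euclidean geometry, and we use quadratic variation. We give a learner whose number of corrections \emph{and own variation} are both bounded by the variation of its target. This loses a polylogarithmic factor at each level, but a geometrically weighted count shows that the losses do not accumulate at the top of the chain.

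\paragraph{Large moments.}
Normalize $\|x\|_p=1$. For $p>2$ our hypotheses have radius about $\eps^{1-p/2}$, which multiplies the number of seeds by the same factor. However, if we only measure coordinates below $\sqrt\eps$, then each seed needs only about $\eps^{p/2-1}n^{1-2/p}$ counters, and the two factors cancel. For coordinates above $\sqrt\eps$, a first-order Taylor expansion is accurate enough, and robust $F_2$ estimation evaluates it. An integral representation of $|t|^p$ separates the two parts for every real $p>2$.

\subsection{Preliminaries}
The vector $x$ starts at $0$ and receives $m\le\poly(n)$ updates, each adding $\pm1$ to a coordinate. Polynomially bounded integer updates can be split into unit updates. The adversary is computationally unbounded and sees all previous outputs. The algorithm may toss fresh private coins. Its space is the number of bits it retains between updates, including all seeds, and we do not restrict the computation within an update. High probability means $1-n^{-c}$ for any desired constant $c$. A quantity is \emph{negligible} if adjusting constants makes it smaller than any desired $n^{-c}$. We assume $1/n\le\eps\le1/2$, since for smaller $\eps$ we can store $x$. Robust algorithms can be run together, because each may regard the others as part of the adversary.

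\begin{lemma}[Nisan's generator \cite{Nis92}, as used in \cite{Ind06}]\label{lem:prg}
Let $N\in\Z^n$ have i.i.d.\ entries bounded by $\poly(n)$. There is a random vector $N'$ with the same bound, generated from $O(\log^2n)$ bits, such that for each fixed $y\in\Z^n$ with polynomially bounded entries, the laws of $\ip{N}{y}$ and $\ip{N'}{y}$ have negligible total variation distance.
\end{lemma}
Indeed, each entry can be sampled from $O(\log n)$ bits up to negligible error, and the sum is computed by a read-once branching program of polynomial width.

\paragraph{Normed spaces.}
Call a finite-dimensional real normed space $\cE$ \emph{$D$-regular}, for $D\ge1$, if $\Psi(\theta)=\frac12\|\theta\|_*^2$ is differentiable on the dual space and
\[\|\nabla\Psi(\theta)-\nabla\Psi(\theta')\|\le D\|\theta-\theta'\|_*.\]
If $1/r+1/r'=1$ and $r'\ge2$, then an $\ell_r$-sum of Euclidean spaces is $r'$-regular: two differentiations and H\"older's inequality bound the Hessian of $\Psi$ by $(r'-1)\|\cdot\|_*^2$ away from zero. An $\ell_2$-sum of $D$-regular spaces is $D$-regular.

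A compact convex set $\cC\subseteq\cE$ is \emph{$R$-admissible} if it lies in the ball of radius $R$ about $0$ and has a $2$-Lipschitz nearest-point map. For a ball about $0$, radial projection is such a map in any norm. In a Euclidean space, projection onto any closed convex set is $1$-Lipschitz.

The \emph{quadratic variation} of a finite sequence $u$ is
\[V(u)=\max_{t_0<\dots<t_k}\sum_{j=1}^k\|u_{t_j}-u_{t_{j-1}}\|^2.\]
Its square root is a seminorm. Deleting terms or repeating them consecutively does not increase $V$, and the variations of consecutive segments add up to at most $V(u)$.

\section{Framework for Adversarially Robust Turnstile Algorithms}\label{sec:framework}
Our framework asks for an estimator in which the effect of earlier updates can be absorbed into a hypothesis.

\begin{definition}[Relocatable estimator]\label{def:rel}
Let $0\in\cX\subseteq\Z^n$ and $F:\cX\to\R$. A \emph{relocatable estimator} for $F$ with size $S$, regularity $D$, radius $R\ge1$, depth $H$, and bias $\alpha$ consists of:
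\begin{itemize}
\item a random seed $\omega\in\Omega$ of at most $S$ bits, and additive maps $A_\omega$ from $\Z^n$ to an abelian group of order at most $2^S$;
\item a $D$-regular space $\cE$, $R$-admissible sets $\cC_0,\dots,\cC_H\subseteq\cE$, and a point $h^*\in\cC_0$;
\item real functions $f_\omega(h,y)$, for $h\in\cE$ and $y\in\cX-\cX$, that depend on $y$ only through $A_\omega y$.
\end{itemize}
They must have the following properties.
\begin{enumerate}
\item Each $f_\omega(\cdot,y)$ is affine and $1$-Lipschitz, and takes values in $[-1,1]$ on every $\cC_\ell$.
\item $|\E_\omega f_\omega(h^*,x)-F(x)|\le\alpha$ for all $x\in\cX$.
\item For all $\ell<H$ and $o,o'\in\cX$ there are $2$-Lipschitz maps $\cM_\omega:\cC_\ell\to\cC_{\ell+1}$ such that, for every $x\in\cX$ and every function $h:\Omega\to\cC_\ell$,
\[\Big|\E_\omega\big[f_\omega(\cM_\omega h(\omega),x-o')-f_\omega(h(\omega),x-o)\big]\Big|\le\alpha.\]
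\end{enumerate}
\end{definition}

The maps $\cM_\omega$ move the origin from $o$ to $o'$, and are used only in the analysis. In this section the adversary interleaves arbitrary updates with at most $m\ge2$ \emph{requests} for an estimate. It promises that $x\in\cX$ at each request.

\subsection{Algorithm}
\paragraph{Sign oracles.}
We compare levels using the following tool. It is a form of the mechanism of \cite{GLL26} that pays only for positive replies. The idea of a hierarchy of reweighted samples is theirs. Appendix~\ref{app:oracle} gives a full proof of the form we need.

\begin{lemma}[Sign oracle]\label{lem:oracle}
Let $K\le T$ be positive integers, let $\alpha,\beta\in(0,1/2)$, and let $\mu$ be a distribution on a finite set $\Omega$. There is a mechanism holding
\[\big(\sqrt K/\alpha+\alpha^{-2}\big)\polylog\big(T/(\alpha\beta)\big)\]
independent samples from $\mu$ that receives up to $T$ adaptively chosen queries $q:\Omega\to[-1,1]$, replies to each with a sign $b\in\{\pm1\}$, and stops after $K$ positive replies. With probability at least $1-\beta$, every reply is \emph{correct}, meaning that $b\cdot\E_\mu q\ge-\alpha$. The mechanism evaluates queries only at its samples, and retains $\polylog(T/(\alpha\beta))$ additional bits per sample.
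\end{lemma}

\paragraph{Parameters.}
Fix a relocatable estimator with bias $\alpha<1/2$ and depth at least $\lceil\log_2m\rceil+1$. Set
\[\Gamma=128D^2L^4,\qquad K=\lceil64\Gamma^2R^2/\alpha^2\rceil,\qquad\eta=\alpha/(12DL),\]
where $L=O(\log(DR/\alpha))$ is the least positive integer for which $K\le2^{L-1}$. After discarding unused sets $\cC_\ell$, we let $H$ be the least integer with $(8\Gamma)^{H-1}\ge m$.

\paragraph{The learner.}
Let $\cC$ be $R$-admissible with nearest-point map $\Pi$. The learner for $\cC$ receives at most $K$ dual vectors $g_1,g_2,\dots$ of norm at most $1$. It starts with $\theta_0=0$. After $t$ vectors its hypothesis is
\[h_t=\Pi(\tilde h_t),\qquad\text{where}\quad\tilde h_t=\eta\sum_{j=0}^{L-1}\nabla\Psi\big(\theta_t-\theta_{2^j\lfloor t/2^j\rfloor}\big).\]
On receiving $g_t$, it takes a subgradient $\nu_t$ of $\dist(\cdot,\cC)$ at $\tilde h_{t-1}$. It rounds $g_t-\nu_t$ to a point $\tilde g_t$ of a fixed lattice, with error at most $\eta/(R+3LK)$ in the dual norm, and sets $\theta_t=\theta_{t-1}+\tilde g_t$. All choices are deterministic. Summing learners over dyadic intervals is familiar from work on dynamic regret, e.g.~\cite{ZCP23}, and the term $\nu_t$ comes from the constraint-set reduction of \cite{CO18}.

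\paragraph{The levels.}
Each level $\ell\in\{0,\dots,H\}$ has an origin $o_\ell\in\cX$ and a hypothesis $h_\ell:\Omega\to\cC_\ell$. Its prediction is
\[F_\ell=\E_\omega f_\ell(\omega),\qquad\text{where}\quad f_\ell(\omega)=f_\omega(h_\ell(\omega),x-o_\ell).\]
Level $0$ always has $o_0=0$ and $h_0=h^*$. For $\ell\ge1$, the value $h_\ell(\omega)$ is the hypothesis of a learner for $\cC_\ell$, with one learner for each $\omega\in\Omega$. Each level $\ell<H$ owns a sign oracle for the seed distribution, with accuracy $\alpha/4$ and cutoff $K$.

To \emph{restart} level $\ell\ge1$, we set $o_\ell=x$, reset its learners, and, if $\ell<H$, give it a new oracle with fresh samples. The periods between restarts are the \emph{epochs} of the level. All levels begin their first epoch at $x=0$.

\begin{algorithm}[ht]
\caption{Answering a request}\label{alg:main}
\begin{algorithmic}[1]
\State Restart level $H$.
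\For{$\ell=0,\dots,H-1$ and $\sigma\in\{\pm1\}$}\label{line:scan}\Comment{One scan}
\State Give oracle $\ell$ the query $\big(\sigma(f_\ell-f_{\ell+1})-3\alpha\big)/4$.
\If{the reply is $+1$}\Comment{A correction of level $\ell+1$}
\State For each $\omega$, give the learner of level $\ell+1$ the vector $\sigma\nabla_hf_\omega(h,x-o_{\ell+1})$.
\If{this was the oracle's $K$-th positive reply}
\State Abort if $\ell=0$, and otherwise restart levels $\ell,\dots,H$.
\EndIf
\State Begin a new scan at line~\ref{line:scan}.
\EndIf
\EndFor
\State \Return $F_H$.
\end{algorithmic}
\end{algorithm}

\paragraph{Interpretation of Algorithm~\ref{alg:main}.}
The origins and the functions $h_\ell$ are determined by the stream and the oracle replies, but they are never stored in full. For each sample $\omega$ of oracle $\ell$, we store $A_\omega(x-o_\ell)$, $A_\omega(x-o_{\ell+1})$, and the learners of levels $\ell$ and $\ell+1$ at $\omega$. These suffice to evaluate the queries at $\omega$ and to carry out corrections. Whenever new samples are drawn, both sketches are zero and both learners have just been reset. Thus a new sample needs no information about the past. Finally, $o_H=x$ throughout a request, so $F_H$ can be computed from the signs that level $H$ has received in its current epoch.

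\subsection{Analysis}
We first bound the regret of the learner. The negative term below is what allows learners to be chained.

\begin{lemma}[Regret and variation]\label{lem:learner}
For $N\le K$ and any $u_1,\dots,u_N\in\cC$, the hypotheses $h=(h_0,\dots,h_N)$ of the learner satisfy
\[\sum_{t=1}^N\ip{g_t}{u_t-h_{t-1}}\le\frac{\alpha N}{2}+\frac1\eta\left(R^2+L\,V(u)-\frac{V(h)}{128D^2L^3}\right).\]
\end{lemma}
\begin{proof}
We have $\|\nu_t\|_*\le1$, so $\|\tilde g_t\|_*\le3$. Since $\|\nabla\Psi(\theta)\|=\|\theta\|_*$, also $\|\tilde h_t\|\le3LK$. The subgradient inequality and $u_t\in\cC$ give $\|\tilde h_{t-1}-h_{t-1}\|\le-\ip{\nu_t}{u_t-\tilde h_{t-1}}$. Therefore
\begin{equation}\label{eq:surrogate}
\ip{g_t}{u_t-h_{t-1}}\le\ip{g_t-\nu_t}{u_t-\tilde h_{t-1}}\le\ip{\tilde g_t}{u_t-\tilde h_{t-1}}+\eta.
\end{equation}
Put $\tilde g_t=0$ and $u_t=u_N$ for $t>N$. For each dyadic subinterval $I$ of $\{1,\dots,2^{L-1}\}$, let $\theta(I)=\sum_{t\in I}\tilde g_t$, and let $Q=\sum_I\|\theta(I)\|_*^2$. Regularity gives $\Psi(\theta+\tilde g_t)\le\Psi(\theta)+\ip{\tilde g_t}{\nabla\Psi(\theta)}+9D/2$. Telescoping within each $I$ and summing over $I$ yields
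\begin{equation}\label{eq:gain}
\sum_{t\le N}\ip{\tilde g_t}{\tilde h_{t-1}}\ge\frac{\eta Q}{2}-\frac92\eta DLN.
\end{equation}

Let $u(I)$ be the first term of $u$ in $I$, and let $I^+$ be the dyadic parent of $I$. Set $u(I^+)=0$ when $I$ is the root. Then $u_t=\sum_{I\ni t}(u(I)-u(I^+))$. The difference $u(I)-u(I^+)$ vanishes for left children. For right children of a fixed length, these differences are increments over disjoint ranges. Hence $\sum_I\|u(I)-u(I^+)\|^2\le R^2+LV(u)$, and
\begin{equation}\label{eq:comparator}
\sum_{t\le N}\ip{\tilde g_t}{u_t}=\sum_I\ip{\theta(I)}{u(I)-u(I^+)}\le\frac{\eta Q}{4}+\frac{R^2+LV(u)}{\eta}.
\end{equation}
By \eqref{eq:surrogate}--\eqref{eq:comparator} and $6\eta DL=\alpha/2$, the sum in the lemma is at most $\alpha N/2+(R^2+LV(u))/\eta-\eta Q/4$.

It remains to bound $V(h)$ in terms of $Q$. Every interval is a disjoint union of at most $2L$ dyadic intervals, and disjoint intervals use different ones. By Cauchy--Schwarz, $V(\theta)\le2LQ$. Each sequence $(\theta_{2^j\lfloor t/2^j\rfloor})_t$ has variation at most $V(\theta)$. Since $\Pi$ is $2$-Lipschitz and $\nabla\Psi$ is $D$-Lipschitz,
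\[\sqrt{V(h)}\le2\eta LD\cdot2\sqrt{2LQ}.\]
Thus $\eta Q/4\ge V(h)/(128\eta D^2L^3)$.
\end{proof}

\begin{lemma}[Number of corrections]\label{lem:count}
In any initial part of the execution in which all oracle replies are correct, oracle $0$ gives fewer than $K$ positive replies, and there are at most $2mK$ corrections in total.
\end{lemma}
\begin{proof}
Let $e_\ell$ be the number of epochs of level $\ell$ and $N_\ell$ the number of corrections it receives. Let $V_\ell$ be the sum, over its epochs, of the expectation over $\omega$ of the variation of $h_\ell(\omega)$ during the epoch. Put $W_\ell=(\alpha^2N_\ell+V_\ell)/R^2$. Thus $e_0=1$ and $W_0=0$.

Consider one epoch of level $\ell+1$. It lies within an epoch of level $\ell$, so both origins are fixed and it has $N\le K$ corrections. Let $\cM_\omega$ be the maps that move the origin from $o_\ell$ to $o_{\ell+1}$. Let $u_t(\omega)$ be the value of $\cM_\omega h_\ell(\omega)$ at the $t$-th correction. A correct positive reply means $\sigma(F_\ell-F_{\ell+1})\ge2\alpha$. By properties 1 and 3 of Definition~\ref{def:rel}, each term on the left of Lemma~\ref{lem:learner} then has expectation at least $\alpha$ over $\omega$. Averaging that lemma and rearranging gives, for this epoch,
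\[\alpha^2N+\E_\omega V(h_{\ell+1}(\omega))\le\Gamma\big(R^2+\E_\omega V(u(\omega))\big).\]
The variation $V(u(\omega))$ is at most four times that of $h_\ell(\omega)$ over the same period. Summing over epochs, we obtain
\begin{equation}\label{eq:W}
W_\ell\le\Gamma(e_\ell+4W_{\ell-1})\qquad(1\le\ell\le H).
\end{equation}

Put $z=1/(8\Gamma)$, so that $N_\ell/K\le z^2W_\ell$. For $1\le\ell<H$, an epoch of level $\ell$ starts either together with an epoch of level $\ell-1$, or because oracle $\ell$ has issued $K$ corrections. Level $H$ restarts with level $H-1$ and at each request. Hence
\begin{equation}\label{eq:e}
e_\ell\le e_{\ell-1}+z^2W_{\ell+1}\quad(1\le\ell<H),\qquad e_H\le e_{H-1}+m.
\end{equation}
Let $\bar W=\sum_{\ell=1}^Hz^\ell W_\ell$ and $\bar e=\sum_{\ell=1}^Hz^\ell e_\ell$. By \eqref{eq:W}, $\bar W\le\Gamma\bar e+\bar W/2$, so $\bar W\le2\Gamma\bar e$. By \eqref{eq:e} and $z^{H-1}m\le1$,
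\[\bar e\le z(2+\bar e+\bar W)\le2z+\bar e/2.\]
Therefore $\bar e\le4z$ and $\bar W\le1$, which gives $N_\ell\le(8\Gamma)^\ell R^2/\alpha^2$. In particular $N_1<K$. Minimality of $H$ gives $(8\Gamma)^H\le64\Gamma^2m$, and so $\sum_\ell N_\ell\le2mK$.
\end{proof}

\begin{theorem}[Framework for turnstile streams]\label{thm:framework}
Let $\alpha,\beta\in(0,1/2)$. Suppose $F$ has a relocatable estimator with size $S$, regularity $D$, radius $R$, bias $\alpha$, and depth $\lceil\log_2m\rceil+1$. Then an adversarially robust algorithm answers $m$ requests, all with additive error $O(\alpha\log m)$, with probability at least $1-\beta$. It uses
\[\frac{D^2R}{\alpha^2}\,(S+\dim\cE)\cdot\polylog\left(\frac{mDR\dim\cE}{\alpha\beta}\right)\]
bits. It can also be implemented with $S\cdot\poly(D,R,1/\alpha,\log(m/\beta))$ bits, regardless of $\dim\cE$.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:main}, giving each oracle $T=8mK$ queries and failure probability $\beta/(3Hm)$. The samples of an oracle influence the execution only through its replies. Thus Lemma~\ref{lem:oracle} applies, with the adversary and all other oracles choosing the queries. By Lemma~\ref{lem:count}, up to the first incorrect reply there are at most $3mK$ scans, at most $3Hm$ oracles are created, and the algorithm does not abort. A union bound shows that all replies are correct with probability at least $1-\beta$.

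In the last scan of a request every reply is negative, so $|F_\ell-F_{\ell+1}|\le4\alpha$ for all $\ell<H$. The prediction of level $0$ is within $\alpha$ of $F(x)$. The output therefore has error at most $(4H+1)\alpha$.

At any time the $H$ oracles hold $D^2R\alpha^{-2}\polylog(mDR/(\alpha\beta))$ samples. Each sample carries a seed, two sketches, and at most two learners. A learner is described by a counter and $L$ lattice vectors. If the lattice is a scaled integer lattice in an Auerbach basis, each coordinate takes $O(\log(K\dim\cE))$ bits. This gives the first bound. For the second, store instead the at most $K$ signs and sketches that the learner has received, and recompute its state when needed.
\end{proof}

\section{Robust \texorpdfstring{$F_p$}{Fp} Estimation for \texorpdfstring{$0\le p\le2$}{0<=p<=2}}
For small $p$, a hypothesis is a single complex number. The underlying oblivious estimator is the characteristic function of a stable sketch~\cite{Ind06,KNW10}.

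\begin{lemma}\label{lem:small}
Let $p\in[0,2]$, $\Lambda\ge1$, and $\cX=\{x\in\Z^n:\|x\|_1\le m\}$. Then $\exp(-F_p(x)/\Lambda)$ has a relocatable estimator of any depth, with negligible bias, $S=O(\log^2n)$, $D=R=1$, and $\dim\cE=2$.
\end{lemma}
\begin{proof}
There is a random angle $\xi$ with $\E e^{\mathrm it\xi}=e^{-|t|^p/\Lambda}$ for all integers $t\ne0$. For $p>0$, take a scaled symmetric $p$-stable variable modulo $2\pi$. For $p=0$, take $0$ with probability $e^{-1/\Lambda}$ and a uniform angle otherwise. Independent copies satisfy $\E\exp(\mathrm i\sum_j\xi_jx_j)=\exp(-F_p(x)/\Lambda)$.

Round each $\xi_j$ to $2\pi N_j/Q$ with $N_j\in\{0,\dots,Q-1\}$, for a large $Q=\poly(n)$, and generate $N$ by Lemma~\ref{lem:prg}. This changes the expectation negligibly for $x\in\cX$. Put $A_\omega y=\ip Ny\bmod Q$ and $\chi_\omega(y)=\exp(2\pi\mathrm iA_\omega y/Q)$. Let $\cE=\mathbb C$, let every $\cC_\ell$ be the unit disc, and set
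\[h^*=1,\qquad f_\omega(h,y)=\operatorname{Re}(h\chi_\omega(y)),\qquad\cM_\omega h=h\chi_\omega(o'-o).\]
Properties 1 and 2 are immediate. Property 3 holds with no error because $\chi_\omega(y+y')=\chi_\omega(y)\chi_\omega(y')$.
\end{proof}

\begin{theorem}\label{thm:small}
For $p\in[0,2]$ there is an adversarially robust turnstile algorithm that, with high probability, outputs a $(1+\eps)$-approximation to $F_p$ at all times using $\tO(\eps^{-2})$ bits. The bound is uniform in $p$.
\end{theorem}
\begin{proof}
For each power of two $\Lambda\in[1,4m^2]$, apply Theorem~\ref{thm:framework} and Lemma~\ref{lem:small} with $\alpha=\Theta(\eps/\log m)$. This gives estimates $y_\Lambda$ of $\exp(-F_p/\Lambda)$ with error at most $\eps/100$, in the stated space. Take the least $\Lambda$ with $y_\Lambda\ge1/2$, which exists because $F_p\le m^2$.

If $\Lambda=1$, then $F_p<1$, so $x=0$ and we output $0$. Otherwise $\exp(-2F_p/\Lambda)<0.51$, so $F_p>\Lambda/3$. Moreover, $y_\Lambda$ and $\exp(-F_p/\Lambda)$ are both at least $0.49$. Hence $-\Lambda\ln y_\Lambda$ differs from $F_p$ by at most $\eps\Lambda/49\le\eps F_p$.
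\end{proof}

\paragraph{Applications to entropy estimation.}
Harvey, Nelson, and Onak~\cite{HNO08} showed that an additive $\eps$-approximation to the entropy of $(|x_i|/\|x\|_1)_i$ is a deterministic function of $(1+\eps/\polylog n)$-approximations to $O(\log n)$ moments, whose exponents lie in $(0,2)$ and do not depend on $x$. Theorem~\ref{thm:small} therefore gives:

\begin{corollary}\label{cor:entropy}
Shannon entropy can be robustly estimated on turnstile streams to additive error $\eps$ using $\tO(\eps^{-2})$ bits.
\end{corollary}

\paragraph{Linear queries.}
The next section uses the following consequence of the case $p=2$.

\begin{lemma}\label{lem:linear}
For $1/\poly(n)\le\gamma<1$ there is a robust turnstile algorithm with $\tO(\gamma^{-2})$ bits that, with high probability, answers $\poly(n)$ adaptive queries $w\in\R^n$ with estimates of $\ip xw$ having error at most $\gamma\|x\|_2\|w\|_2$.
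\end{lemma}
\begin{proof}
Run the $F_2$ algorithm with accuracy $\gamma/100$ on $Qx$, where $Q=\lceil100\sqrt n/\gamma\rceil$. Let $s$ be its current estimate of $\|Qx\|_2$. If $s=0$ or $w=0$, answer $0$. Otherwise round $sw/\|w\|_2$ to an integer vector $w'$. Temporary updates give estimates of $\|Qx\pm w'\|_2^2$. A quarter of their difference is within $\gamma s^2/50$ of $\ip{Qx}{w'}$. Rounding changes this inner product by at most $\sqrt n\|Qx\|_2/2\le\gamma s^2/100$. Multiply the estimate by $\|w\|_2/(Qs)$. The simulated stream still has polynomial length.
\end{proof}

\section{Robust \texorpdfstring{$F_p$}{Fp} Estimation for Real \texorpdfstring{$p>2$}{p>2}}
Fix $p>2$ and put $\kappa=n^{1-2/p}$, so that $\|y\|_2^2\le\kappa\|y\|_p^2$. Constants in this section may depend on $p$. We first assume that $\|x\|_p\le\Lambda$ at every request, for a known $\Lambda\in[1,\poly(n)]$, and remove this promise at the end. We divide all vectors by $\Lambda$, so that $\cX=\{x\in\Lambda^{-1}\Z^n:\|x\|_p\le1\}$.

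Let $n^{-1/p}\le\delta\le2^{-8}$. We aim for additive error $\tO(\delta)$ with $\tO(\kappa/\delta^2)$ bits. Let $d=\lceil C\log n\rceil$ for a large constant $C$, and define
\[\phi(t)=\sin^{2d}t,\qquad c_\phi=\int_0^\infty\phi(s)s^{-p-1}\,ds.\]
The function $\phi$ is even and $2d$-Lipschitz, takes values in $[0,1]$, and is at most $4^{-d}$ on $[-1/2,1/2]$. The integral converges, and a neighborhood of $\pi/2$ shows that $c_\phi=\Omega(d^{-1/2})$. Substituting $s=|t|/a$ gives $c_\phi|t|^p=\int_0^\infty\phi(t/a)a^{p-1}\,da$. We split this integral at $1/n$ and $\sqrt\delta$:
\begin{equation}\label{eq:split}
c_\phi F_p(x)=G(x)+\sum_i\psi(x_i)+O(1/n),
\end{equation}
where
\[G(x)=\int_{1/n}^{\sqrt\delta}\sum_i\phi(x_i/a)\,a^{p-1}\,da,\qquad\psi(t)=\int_{\sqrt\delta}^\infty\phi(t/a)\,a^{p-1}\,da.\]

\subsection{The Heavy Part}
\begin{lemma}\label{lem:heavy}
At requests with $x\in\cX$, the sum $\sum_i\psi(x_i)$ can be robustly estimated to additive error $O(d^2\delta)$ using $\tO(\kappa/\delta^2)$ bits.
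\end{lemma}
\begin{proof}
We have $|\phi'(s)|\le2d\min(1,|s|^{2d-1})$ and $|\phi''(s)|\le4d^2\min(1,|s|^{2d-2})$. Differentiating under the integral and substituting $s=|t|/a$ gives
\begin{align*}
|\psi'(t)|&\le|t|^{p-1}\int_0^\infty|\phi'(s)|s^{-p}\,ds=O(d)|t|^{p-1},\\
|\psi''(t)|&\le|t|^{p-2}\int_0^\infty|\phi''(s)|s^{1-p}\,ds=O(d^2)|t|^{p-2}.
\end{align*}
Also $\psi(t)\le4^{-d}$ for $|t|\le\sqrt\delta/2$, because $\phi(s)\le s^{2d}$.

Use Lemma~\ref{lem:linear} with $\gamma=\delta/\sqrt\kappa$, so that a query $w$ has error at most $\delta\|w\|_2$. Query the standard basis vectors to get $\hat x_i$ with $|\hat x_i-x_i|\le\delta$, and keep the set $J=\{i:|\hat x_i|\ge\sqrt\delta/4\}$. Coordinates outside $J$ have $|x_i|\le\sqrt\delta/2$ and contribute negligibly. Coordinates in $J$ have $|x_i|\ge\sqrt\delta/8\ge\delta$. In particular $|J|=O(\delta^{-p/2})=O(\kappa/\delta^2)$.

Let $w_i=\psi'(\hat x_i)$ for $i\in J$ and $w_i=0$ otherwise. By Taylor's theorem,
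\[\Big|\sum_{i\in J}\psi(x_i)-\sum_{i\in J}\psi(\hat x_i)-\ip{x-\hat x}{w}\Big|\le O(d^2\delta^2)\sum_{i\in J}|x_i|^{p-2}\le O(d^2\delta)\sum_{i\in J}|x_i|^p=O(d^2\delta).\]
The only unknown term in this approximation is $\ip xw$. Since $2p-2\ge p$, we have $\|w\|_2^2=O(d^2)\sum_i|x_i|^{2p-2}=O(d^2)$. One more query estimates $\ip xw$ within $O(d\delta)$.
\end{proof}

\subsection{A Relocatable Estimator for the Light Part}
Set
\[H=\lceil\log_2m\rceil+1,\quad\tau=\frac1{4H},\quad B=\big\lceil16(d/\tau)^2\kappa\delta^{p/2-1}\big\rceil,\quad k=\big\lceil12(4d/\tau)^p\big\rceil.\]
Here $k=\tO(1)$. Since $\delta\ge n^{-1/p}$ implies $\kappa\delta^{p/2-1}\ge1$, we have $B=\tO(\kappa\delta^{p/2-1})$. Let $\cT$ be the space of real trigonometric polynomials of degree at most $2d$, with the normalized $L_2$ norm on $[0,2\pi]$. It contains $\phi$, translations are isometries of it, and $\|v\|\le\sup|v|\le\sqrt{4d+1}\,\|v\|$ for $v\in\cT$.

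\paragraph{Buckets.}
Our measurements have Poisson coefficients; see \cite{PW25} for related uses of L\'evy processes in sketching. Small coordinates bias such measurements. We cancel the bias by extrapolating in the Poisson rate at Chebyshev nodes, much as \cite{HNO08} extrapolate in the exponent.

Let $t_j=\sin^2(j\pi/2d)$ for $0\le j\le d$, and let $c_j$ be the derivative at $0$ of the $j$-th Lagrange polynomial for these nodes. Then $g'(0)=\sum_jc_jg(t_j)$ for all polynomials $g$ of degree at most $d$. The $c_j$ alternate in sign. The Chebyshev polynomial $T_d(1-2t)$ has values $(-1)^j$ at the nodes and derivative $-2d^2$ at $0$, so $\sum_j|c_j|=2d^2$.

A \emph{bucket} is drawn as follows. Choose $a\in[1/n,\sqrt\delta]$ with density proportional to $1/a$. Independently choose $j$ with probability $|c_j|/(2d^2)$, and put $\varsigma=\operatorname{sign}(c_j)$. Let $N_1,\dots,N_n$ be independent, each the difference of two independent Poisson variables of mean $t_ja^p/(2B)$. The bucket measures
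\[Y(y)=\ip Ny/a.\]
To describe it with $\tO(1)$ bits, we round $a$ down to $O(\log n)$ bits, truncate the $N_i$ at magnitude $n$, and generate $N$ by Lemma~\ref{lem:prg}. The map $Y$ remains exactly additive. Given $a$ and $j$, truncation and the generator change the law of $Y(y)$ negligibly for each fixed $y$. We may therefore calculate with the ideal Poisson variables.

\begin{lemma}[One bucket]\label{lem:bucket}
For every value of $a$ and every $y\in\Lambda^{-1}\Z^n$ with $\|y\|_p\le4$:
\begin{enumerate}
\item $\Pr[\,|Y(y)|>\tau\mid a\,]\le k/(6B)$.
\item $\E[\varsigma\phi(Y(y))\mid a]$ differs negligibly from $\dfrac{a^p}{2d^2B}\sum_i\phi(y_i/a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\lambda=a^p/B$. By the choice of $B$,
\begin{equation}\label{eq:variance}
\lambda\|y\|_2^2/a^2\le16\kappa a^{p-2}/B\le(\tau/d)^2.
\end{equation}
At most $(4d/(\tau a))^p$ coordinates have $|y_i|>a\tau/d$. The probability that any of them has $N_i\ne0$ is at most $(4d/\tau)^p/B$. Let $Y'$ be the contribution of the other coordinates. Since $\cosh s-1\le s^2$ for $|s|\le1$, inequality \eqref{eq:variance} gives $\E\exp(\pm dY'/\tau)\le e$. Thus $\Pr[|Y'|>\tau]\le2e^{1-d}$, which is negligible. This proves part 1.

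For part 2, let $Y_t$ be the ideal measurement with $t$ in place of $t_j$. It is a compound Poisson process with generator
\[(\mathcal Gv)(s)=\frac\lambda2\sum_i\big(v(s+y_i/a)+v(s-y_i/a)-2v(s)\big).\]
This operator preserves $\cT$. Bernstein's inequality for trigonometric polynomials gives $\sup|v''|\le4d^2\sup|v|$ on $\cT$. Together with \eqref{eq:variance}, it yields $\sup|\mathcal Gv|\le2\tau^2\sup|v|\le\sup|v|$. Hence $g(t)=\E\phi(Y_t)$ satisfies
\[|g^{(r)}(t)|=|\E(\mathcal G^r\phi)(Y_t)|\le1\quad\text{for all }r,\qquad g'(0)=\lambda\sum_i\phi(y_i/a).\]
On $[0,1]$, the function $g$ is within $1/(d+1)!$ of its Taylor polynomial of degree $d$ at $0$. So $\sum_jc_jg(t_j)/(2d^2)$ is within $1/(d+1)!$ of $g'(0)/(2d^2)$, as required.
\end{proof}

Moving the origin shifts the value of every bucket. A few buckets shift far, and we record their effect in a component $u$ that has small $\ell_1$ norm. The others shift only slightly, and we record their effect in a component $v$ that nearly vanishes around zero. To keep $v$ small in $\ell_2$, we ignore very small coordinates of the shift. Part 2 of Lemma~\ref{lem:bucket} shows that this is harmless on average.

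\begin{lemma}\label{lem:light}
There is a number $Z'=\tO(1)$ such that $G/Z'$ has a relocatable estimator on $\cX$ with depth $H$, bias $\delta$, regularity $O(\log n)$, radius $\tO(\delta^{1-p/2})$, and $S+\dim\cE=\tO(B)$.
\end{lemma}
\begin{proof}
A seed consists of $B$ independent buckets $(a_b,\varsigma_b,Y_b)$. The sketch stores the underlying integer inner products, modulo a number $\poly(n)$ large enough to recover them on $\cX-\cX$.

\emph{Hypotheses.}
Let $r'=\log_2B\ge2$ and $1/r+1/r'=1$. For $u\in\cT^B$, write $\|u\|_r=(\sum_b\|u_b\|^r)^{1/r}$, so that $\|u\|_r\le\|u\|_1\le2\|u\|_r$. Let $\cE=\cT^B\times\cT^B$ with
\[\|(u,v)\|^2=\|u\|_r^2+2k\|v\|_2^2.\]
This space is $r'$-regular. Put $\rho=2d\sqrt{k\delta^{2-p}}$. Let $\cC_\ell$ consist of the pairs with $\|u\|_r\le2kH\ell$ and $\|v\|_2\le\ell\rho$ such that, for all $b$,
\[\sup|v_b|\le\ell,\qquad|v_b(t)|\le\ell4^{-d}\quad\text{for }|t|\le\tfrac12-\ell\tau.\]
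This is the product of a ball and a convex subset of a Euclidean space. It is therefore $R$-admissible with $R=\tO(\delta^{1-p/2})$. Let $h^*=0$.

\emph{Predictions.}
First consider
\[\bar f_\omega((u,v),y)=\sum_{b=1}^B\varsigma_b\,(\phi+u_b+v_b)(Y_b(y)).\]
Call bucket $b$ \emph{active} for $y$ if $|Y_b(y)|>\tau$. If more than $k$ buckets are active, set $f_\omega=0$. Otherwise obtain $f_\omega$ from $\bar f_\omega$ by dropping the terms $v_b$ of inactive buckets and dividing by a number $Z$. Before this division, the three parts of the sum are bounded in absolute value by
\[k+B4^{-d},\qquad2\sqrt{4d+1}\,\|u\|_r,\qquad\min\Big(k\max_b\sup|v_b|,\ \sqrt{k(4d+1)}\,\|v\|_2\Big).\]
Thus a sufficiently large $Z=\tO(1)$ gives property 1.

We use the following Chernoff bound: a sum of independent $[0,1]$-valued variables with mean at most $s/6$ exceeds $s$ with probability at most $2^{-s}$. By Lemma~\ref{lem:bucket}, for fixed $y\in\cX-\cX$, more than $k$ buckets are active with negligible probability. On each $\cC_\ell$ we have $|\bar f_\omega|=\tO(B)$. The dropped terms total at most $BH4^{-d}$, because $\tau\le1/2-H\tau$. Consequently,
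\begin{equation}\label{eq:truncate}
\E_\omega\sup_{h\in\cC_\ell}\big|Zf_\omega(h,y)-\bar f_\omega(h,y)\big|\quad\text{is negligible.}
\end{equation}
Part 2 of Lemma~\ref{lem:bucket} now gives property 2, with $Z'=2d^2Z\ln(n\sqrt\delta)$. The rounding of $a$ has negligible effect here, since $a^p\sum_i\phi(x_i/a)$ is $\poly(n)$-Lipschitz in $a$ on the relevant range.

\emph{Relocation.}
Fix $\ell<H$ and $o,o'\in\cX$, and put $z=o'-o$, so that $\|z\|_p\le2$. Let $z^{(a)}$ be $z$ with all entries of magnitude at most $\delta a$ replaced by zero. Define
\[s_b=Y_b(z),\qquad\bar s_b=Y_b(z^{(a_b)}),\qquad I=\{b:\max(|s_b|,|\bar s_b|)>\tau\}.\]
An ideal bucket satisfies
\[\E[\bar s_b^2\mid a_b=a]\le\frac{a^{p-2}}B\sum_{|z_i|>\delta a}z_i^2\le\frac{2^p\delta^{2-p}}B.\]
For the actual bucket, $\E\min(1,\bar s_b^2)$ obeys the same bound up to a negligible term. By this estimate, Lemma~\ref{lem:bucket}, and the Chernoff bound, the following holds except with negligible probability:
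\begin{equation}\label{eq:good}
|I|\le2k,\qquad\sum_b\min(1,\bar s_b^2)\le k\delta^{2-p}.
\end{equation}
If \eqref{eq:good} fails, let $\cM_\omega=0$. Otherwise put $w_b=v_b(s_b+\cdot)+\phi(\bar s_b+\cdot)-\phi$, and define $\cM_\omega(u,v)=(u',v')$ by
\[u'_b=u_b(s_b+\cdot)+\mathbf 1_{b\in I}\,w_b,\qquad v'_b=\mathbf 1_{b\notin I}\,w_b.\]

We check that $(u',v')\in\cC_{\ell+1}$. First, $\sup|w_b|\le\ell+1\le H$, which also gives $\|u'\|_r\le\|u\|_r+2kH$. Next, $\|\phi(\bar s_b+\cdot)-\phi\|\le2d\min(1,|\bar s_b|)$, so $\|v'\|_2\le\|v\|_2+\rho$. Finally, let $b\notin I$ and $|t|\le1/2-(\ell+1)\tau$. Then $t$, $s_b+t$, and $\bar s_b+t$ all have magnitude at most $1/2-\ell\tau$, so $|w_b(t)|\le(\ell+1)4^{-d}$.

The map $\cM_\omega$ is affine. Let $v_I$ denote the restriction of $v$ to $I$, so that $\|v_I\|_r\le\sqrt{2k}\|v_I\|_2$. The linear part of $\cM_\omega$ sends $(u,v)$ to a pair of squared norm at most
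\[2\|u\|_r^2+4k\|v_I\|_2^2+2k\|v_{I^c}\|_2^2\le2\|(u,v)\|^2.\]
Hence $\cM_\omega$ is $2$-Lipschitz.

It remains to bound the bias. Fix $x\in\cX$, and put $y=x-o$ and $y'=x-o'=y-z$. When \eqref{eq:good} holds, every $h\in\cC_\ell$ satisfies
\[\bar f_\omega(\cM_\omega h,y')-\bar f_\omega(h,y)=\sum_b\varsigma_b\Big(\phi\big(Y_b(z^{(a_b)}+y')\big)-\phi\big(Y_b(y)\big)\Big).\]
The right side does not depend on $h$. By Lemma~\ref{lem:bucket}, the absolute value of its expectation is, up to a negligible term, at most
\[\frac1{2d^2}\max_a\ a^p\sum_i\Big|\phi\big((z^{(a)}_i+y'_i)/a\big)-\phi(y_i/a)\Big|.\]
In each summand the two arguments differ by at most $\delta$. If $|y_i|\le a/4$, the summand is at most $4^{-d}$. At most $(8/a)^p$ coordinates remain, and each contributes at most $2d\delta$. The expectation is therefore $O(\delta)$. Seeds that violate \eqref{eq:good} contribute negligibly. By \eqref{eq:truncate}, dividing by a sufficiently large $Z=\tO(1)$ gives property 3.
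\end{proof}

\subsection{\texorpdfstring{$F_p$}{Fp} Estimation Algorithm}
\begin{theorem}\label{thm:large}
For every real $p>2$ there is an adversarially robust turnstile algorithm that, with high probability, outputs a $(1+\eps)$-approximation to $F_p$ at all times using $\tO(\eps^{-2}n^{1-2/p})$ bits.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:framework} and Lemma~\ref{lem:light} estimate $G$ within $\tO(\delta)$ using
\[\tO\big(\delta^{-2}\cdot\delta^{1-p/2}\cdot\kappa\delta^{p/2-1}\big)=\tO(\kappa/\delta^2)\]
bits. Combine this with Lemma~\ref{lem:heavy} and \eqref{eq:split}, and take $\delta=\eps/\polylog n$ sufficiently small. If this makes $\delta<n^{-1/p}$, then $\kappa/\delta^2>n$ and we simply store $x$. Otherwise, undoing the normalization, we have an algorithm $\mathcal A_\Lambda$ with $\tO(\kappa/\eps^2)$ bits and additive error at most $\frac\eps4(\Lambda/18)^p$, provided $\|x\|_p\le\Lambda$ at all of its requests.

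Run $\mathcal A_\Lambda$ for every power of two $\Lambda\in[1,18m]$, and pass all updates to every copy. After an update, let $s$ be the $p$-th root of our previous output, initially $0$. Send a request only to the copy with the least $\Lambda\ge2s+1$. Output its estimate, or output $0$ if the estimate is below $1/2$.

If the previous output was correct, then $s$ is within a factor of two of the previous norm. An update changes the norm by at most $1$, so
\[\|x\|_p\le\Lambda\le18\max(1,\|x\|_p).\]
Thus the promise holds, and the error is at most $\frac\eps4\max(1,F_p(x))$ unless this copy fails. Since $F_p(x)$ is either $0$ or at least $1$, the new output is then correct. A first incorrect output would require some copy to fail while its promise had always held. A union bound over the $O(\log n)$ copies completes the proof.
\end{proof}

\section{Robustness for Arbitrary Linear Sketches}
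A \emph{linear sketch of $S$ bits} has a random seed $\omega$ of at most $S$ bits, additive maps $A_\omega$ from $\Z^n$ to an abelian group $U$ of order at most $2^S$, and a decoder that maps $(\omega,A_\omega x)$ into a fixed set of at most $2^S$ real numbers. Bounded integer counters fit this definition after reduction modulo a large integer. We now prove Theorem~\ref{thm:informal}.

\begin{theorem}\label{thm:general}
For each $x\in\Z^n$ with $\|x\|_1\le m$, let $I(x)\subseteq\R$ be an interval of acceptable answers. Suppose a linear sketch of $S$ bits outputs a number in $I(x)$ with probability at least $2/3$ for each fixed such $x$. Then an adversarially robust turnstile algorithm with $\poly(S,\log n)$ bits outputs a number in $I(x)$ at all times, with high probability.
\end{theorem}
\begin{proof}
We may assume $S\le n$, since otherwise we store $x$. List the possible outputs as $y_1<y_2<\cdots$. Append $S$ coordinates to $x$, which the algorithm itself updates to encode an index $j$ in binary. Append their values modulo $2$ to the sketch. This gives additive maps $A'_\omega$ into $U'=U\times\Z_2^S$. For $g\in U'$, let $\chi_\omega(g)\in\{0,1\}$ indicate whether the decoded output has index at most the encoded index.

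Let $\cE=\R^{U'}$ with the $\ell_r$ norm, where $r'=2S$. Let every $\cC_\ell$ be its unit ball, let $h^*$ be the indicator of $0$, and put
\[f_\omega(h,y)=\frac12\sum_{g\in U'}h(g)\,\chi_\omega(g+A'_\omega y).\]
This functional has dual norm at most $\frac12|U'|^{1/r'}\le1$. The translation $(\cM_\omega h)(g)=h(g-A'_\omega(o'-o))$ is an isometry and satisfies property 3 exactly. We thus have an unbiased relocatable estimator, with $D=2S$ and $R=1$, for half the probability that the sketch outputs at most $y_j$.

Apply the second space bound of Theorem~\ref{thm:framework} with $O(mS)$ requests and $\alpha=\Theta(1/\log n)$. We obtain robust estimates of these probabilities within $1/10$, using $\poly(S,\log n)$ bits. After each update, binary search finds an index $j$ whose estimate is at least $1/2$ while that of $j-1$ is below $1/2$. Here index $0$ has estimate $0$, and the last index has estimate $1$. The sketch then outputs at most $y_j$ with probability greater than $1/3$, and at least $y_j$ with probability greater than $1/3$. So $I(x)$ contains a number at most $y_j$ and a number at least $y_j$, and therefore contains $y_j$.
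\end{proof}

\begin{thebibliography}{GLW+26b}
\small
\bibitem[ACSS23]{ACSS23} I.~Attias, E.~Cohen, M.~Shechner, and U.~Stemmer. A framework for adversarial streaming via differential privacy and difference estimators. ITCS 2023.
\bibitem[BEO22]{BEO22} O.~Ben-Eliezer, T.~Eden, and K.~Onak. Adversarially robust streaming via dense-sparse trade-offs. SOSA 2022.
\bibitem[BJWY20]{BJWY20} O.~Ben-Eliezer, R.~Jayaram, D.~P.~Woodruff, and E.~Yogev. A framework for adversarially robust streaming algorithms. PODS 2020.
\bibitem[BNS+16]{BNS16} R.~Bassily, K.~Nissim, A.~Smith, T.~Steinke, U.~Stemmer, and J.~Ullman. Algorithmic stability for adaptive data analysis. STOC 2016.
\bibitem[CO18]{CO18} A.~Cutkosky and F.~Orabona. Black-box reductions for parameter-free online learning in Banach spaces. COLT 2018.
\bibitem[DR14]{DR14} C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. Found.\ Trends Theor.\ Comput.\ Sci., 2014.
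\bibitem[FS17]{FS17} V.~Feldman and T.~Steinke. Generalization for adaptively-chosen estimators via stable median. COLT 2017.
\bibitem[Gan12]{Gan12} S.~Ganguly. A lower bound for estimating high moments of a data stream. arXiv:1201.0253.
\bibitem[GLL+26]{GLL26} E.~Gribelyuk, H.~Lin, X.~Lyu, M.~Majid, D.~P.~Woodruff, H.~Yu, and S.~Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699.
\bibitem[GLW+25]{GLW25} E.~Gribelyuk, H.~Lin, D.~P.~Woodruff, H.~Yu, and S.~Zhou. Lifting linear sketches: optimal lower bounds and adversarial robustness. STOC 2025.
\bibitem[GLW+26a]{GLW26a} E.~Gribelyuk, H.~Lin, D.~P.~Woodruff, H.~Yu, and S.~Zhou. Adversarial robustness on insertion-deletion streams. STOC 2026. arXiv:2602.20854.
\bibitem[GLW+26b]{GLW26b} E.~Gribelyuk, H.~Lin, D.~P.~Woodruff, H.~Yu, and S.~Zhou. Adversarial robustness for small frequency moments and a weak equivalence theorem for turnstile streams. arXiv:2607.06312.
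\bibitem[HKM+20]{HKM20} A.~Hassidim, H.~Kaplan, Y.~Mansour, Y.~Matias, and U.~Stemmer. Adversarially robust streaming algorithms via differential privacy. NeurIPS 2020.
\bibitem[HNO08]{HNO08} N.~Harvey, J.~Nelson, and K.~Onak. Sketching and streaming entropy via approximation theory. FOCS 2008.
\bibitem[HW13]{HW13} M.~Hardt and D.~P.~Woodruff. How robust are linear sketches to adaptive inputs? STOC 2013.
\bibitem[Ind06]{Ind06} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J.~ACM, 2006.
\bibitem[KMNS21]{KMNS21} H.~Kaplan, Y.~Mansour, K.~Nissim, and U.~Stemmer. Separating adaptive streaming from oblivious streaming using the bounded storage model. CRYPTO 2021.
\bibitem[KNW10]{KNW10} D.~Kane, J.~Nelson, and D.~P.~Woodruff. On the exact space complexity of sketching and streaming small norms. SODA 2010.
\bibitem[Nis92]{Nis92} N.~Nisan. Pseudorandom generators for space-bounded computation. Combinatorica, 1992.
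\bibitem[PW25]{PW25} S.~Pettie and D.~Wang. Sketching, moment estimation, and the L\'evy--Khintchine representation theorem. ITCS 2025.
\bibitem[Woo04]{Woo04} D.~P.~Woodruff. Optimal space lower bounds for all frequency moments. SODA 2004.
\bibitem[WZ21]{WZ21} D.~P.~Woodruff and S.~Zhou. Tight bounds for adversarially robust streams and sliding windows via difference estimators. FOCS 2021. arXiv:2011.07471.
\bibitem[ZCP23]{ZCP23} Z.~Zhang, A.~Cutkosky, and I.~Paschalidis. Unconstrained dynamic regret via sparse coding. arXiv:2301.13349.
\end{thebibliography}

\appendix
\section{Appendix: The Sign Oracle}\label{app:oracle}
We prove Lemma~\ref{lem:oracle}. As in \cite{GLL26}, we use blocks of samples with geometrically decreasing privacy parameters, and each block corrects a reweighting of the previous one. In this appendix, $\epsilon$ and $\delta$ denote differential privacy parameters. We write $\mu q$ for a population mean and $\hat\mu q$ for an empirical mean.

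\begin{theorem}[Sparse vector {\cite[Section 3.6]{DR14}}]\label{thm:sv}
Given a threshold, a cutoff $c$, and a dataset of size
\[s\ge C\sqrt{c\log(1/\delta)}\,\log(Tc/\beta)/(\epsilon\zeta)\]
for a large constant $C$, there is an $(\epsilon,\delta)$-differentially private mechanism that answers up to $T$ adaptive queries $q:\Omega\to[-2,2]$ with ``above'' or ``below'', and halts after $c$ answers ``above''. With probability at least $1-\beta$, every ``above'' has $\hat\mu q$ at least the threshold minus $\zeta$, and every ``below'' has $\hat\mu q$ at most the threshold plus $\zeta$.
\end{theorem}
Its state is a counter and a noisy threshold. If empirical means are rounded to multiples of $1/s$ and the noise is discrete Laplace, these take logarithmically many bits on the event in the theorem.

We also need a multiplicative generalization bound in the style of \cite{FS17}. We include its proof, which uses the monitor argument of \cite{BNS16}.

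\begin{lemma}\label{lem:gen}
Let $\epsilon\le1/32$ and $\beta\le1/2$. Suppose an $(\epsilon,\delta)$-differentially private algorithm receives $s$ independent samples from $\mu$ and outputs $X:\Omega\to[0,1]$. With probability at least $1-\beta$,
\[|\hat\mu X-\mu X|\le3\epsilon\,\mu X+O\left(\frac{\log(1/\beta)}{\epsilon s}+\frac\delta\beta\right).\]
\end{lemma}
\begin{proof}
Run $t=\lceil1/\beta\rceil$ independent copies, with outputs $X_1,\dots,X_t$. For $j\le t$ and $\sigma=\pm1$, give the candidate $(j,\sigma,X_j)$ the score $\sigma(\hat\mu_jX_j-\mu X_j)-3\epsilon\mu X_j$. Add the candidate $(1,1,0)$, whose score is $0$. Select a candidate $(j,\sigma,X)$ by the $\epsilon$-private exponential mechanism. Its expected score is at least the maximum score minus $2\ln(2t+1)/(\epsilon s)$, and the whole procedure is $(2\epsilon,\delta)$-private.

Fix $j_0$, $\sigma_0$, and one sample $\omega$ of copy $j_0$. Let $\mathbf 1$ indicate that $(j,\sigma)=(j_0,\sigma_0)$. Replacing $\omega$ in the input by an independent sample, while still evaluating $X$ at $\omega$, turns $\E[\mathbf 1X(\omega)]$ into $\E[\mathbf 1\mu X]$. By privacy, these two numbers differ by at most $3\epsilon\E[\mathbf 1\mu X]+\delta$. Average over the samples of copy $j_0$, and sum over $j_0$ and $\sigma_0$. This shows that the selected score has expectation at most $2t\delta$.

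The maximum score is thus a nonnegative variable with mean at most $\gamma=2t\delta+2\ln(2t+1)/(\epsilon s)$. It exceeds $2\gamma$ with probability at most $1/2$. If a single copy had $|\hat\mu X-\mu X|>3\epsilon\mu X+2\gamma$ with probability more than $\beta$, the maximum would exceed $2\gamma$ with probability at least $1-1/e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $J=\lceil\log_2(1/\alpha)\rceil$, $\zeta=\alpha/(6J+4)$, and $\epsilon_i=2^{-i}/32$ for $0\le i\le J$. Set
\[\rho_i=8\epsilon_{i-1},\qquad K_i=\big\lceil(64\epsilon_{i-1}/\zeta)^2\big\rceil\quad(1\le i\le J),\qquad K_0=K+1+\sum_{i\ge1}K_i.\]
We use independent blocks $0,\dots,J$ of $s$ samples each, with empirical means $\hat\mu_i$. Block $i$ is accessed only through Theorem~\ref{thm:sv}, with privacy $(\epsilon_i,\delta)$, accuracy $\zeta$, cutoff $K_i$, and threshold $3i\zeta$. We take $\delta$ and the individual failure probabilities to be sufficiently small powers of $\alpha\beta/T$. Note that $\sqrt{K_i}/\epsilon_i=O(1/\zeta)$ for $i\ge1$, and $\sqrt{K_0}/\epsilon_0=O(\sqrt K+1/\zeta)$. So
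\[s=(\sqrt K/\alpha+\alpha^{-2})\polylog(T/(\alpha\beta))\]
suffices for every block. It also makes the additive term of Lemma~\ref{lem:gen}, for functions with values in $[0,2]$, at most $\gamma=\zeta/12$.

\emph{The mechanism.}
For $1\le i\le J$, maintain a weight function $w_i:\Omega\to[1-\rho_i,1+\rho_i]$, initially $1$. Only its values at the samples are stored. Given a query $q$, put $q_J=q$ and $q_{i-1}=w_iq_i$. Since $\sum_i\rho_i\le1/2$, we have $|q_i|\le2$.

Start with $b_{-1}=-1$. For $i=0,\dots,J$, submit $-b_{i-1}q_i$ to block $i$. If the answer is ``above'', then block $i$ \emph{overrules} and we set $b_i=-b_{i-1}$. Otherwise $b_i=b_{i-1}$. Reply with $b_J$. Then, for each block $i\ge1$ that overruled, add $\rho_ib_iq_i/(2\sqrt{K_i})$ to $w_i$, clip to $[1-\rho_i,1+\rho_i]$, and round within this interval to precision $\rho_i/(4K_i)$. If some block has now reached its cutoff, halt with failure.

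The functions $w_i$ and $q_i$ are determined by the queries and the sparse vector answers. Hence the whole transcript is $(\epsilon_i,\delta)$-private with respect to block $i$. For $i\ge1$, let $X_i$ be the average of the functions $b_iq_i$ over the rounds in which block $i$ overruled, if it reached its cutoff, and let $X_i=0$ otherwise. By a union bound, the following all hold with probability at least $1-\beta$: every sparse vector answer is accurate; Lemma~\ref{lem:gen} holds for the positive and negative parts of each $X_i$ on blocks $i-1$ and $i$; and it holds for the positive and negative parts of each query on block $J$. Assume this event.

\emph{Accuracy.}
In every round, $b_i\hat\mu_iq_i\ge-(3i+1)\zeta$. Taking $i=J$ gives
\[b_J\,\mu q\ge-(3J+1)\zeta-3\epsilon_J-2\gamma\ge-\alpha.\]

\emph{No block reaches its cutoff.}
When block $i\ge1$ overrules, we have $b_i\hat\mu_iq_i\ge(3i-1)\zeta$ and $b_i\hat\mu_{i-1}q_{i-1}\le(3i-2)\zeta$. Thus
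\begin{equation}\label{eq:overrule}
\hat\mu_i(b_iq_i)-\hat\mu_{i-1}(w_ib_iq_i)\ge\zeta.
\end{equation}
Suppose this happens $K_i$ times, and abbreviate $X=X_i$ and $\epsilon=\epsilon_{i-1}$. At each $\omega$, the weight $w_i(\omega)$ performs projected gradient ascent. Telescoping its squared distance to $1+\rho_i\operatorname{sign}X(\omega)$ bounds its regret against this constant by $2\rho_i\sqrt{K_i}$, and rounding adds at most $\rho_i\sqrt{K_i}$. The average of $w_ib_iq_i$ over these rounds is therefore pointwise at least $X+\rho_i|X|-3\rho_i/\sqrt{K_i}$. Averaging \eqref{eq:overrule} gives
\[\zeta\le\hat\mu_iX-\hat\mu_{i-1}X-8\epsilon\,\hat\mu_{i-1}|X|+\frac{24\epsilon}{\sqrt{K_i}}.\]
By Lemma~\ref{lem:gen}, $\hat\mu_iX-\hat\mu_{i-1}X\le6\epsilon\mu|X|+4\gamma$ and $8\epsilon\hat\mu_{i-1}|X|\ge6\epsilon\mu|X|-2\gamma$. Hence $\zeta\le6\gamma+3\zeta/8<\zeta$, a contradiction.

Finally, whenever block $0$ overrules, either the reply is $+1$ or a later block also overrules. So block $0$ overrules at most $K+\sum_{i\ge1}K_i<K_0$ times, and the mechanism never halts with failure.
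\end{proof}

\end{document}
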